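\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ol}{\overline}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}

\title{Disk potentials and exact fillings of lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the standard contact lens space $S^{2n-1}/\Z_n$ has no exact symplectic filling for any $n\ge 3$. In particular, the link of $\C^3/\Z_3$ is not exactly fillable. These are the first lens spaces beyond the terminal range, in which Eliashberg's question on exact fillings was studied by Zhou and Ghiggini--Niederkr\"uger. No assumption is made on the topology or the Chern class of the filling. The proof adapts to contact fillings the obstruction that Blakey--Chanda--Sun--Woodward found for Lagrangian fillings, using holomorphic curves of least area and the disk potential of the lifted Clifford torus.
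\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we use disk potentials to obstruct exact fillings of circle-fibered contact manifolds. Let $\Z_k$ act on $\C^n$ by scalars, and give the lens space
\[ S^{2n-1}/\Z_k \]
the contact structure defined by the complex tangencies. It is the link of the singularity $\C^n/\Z_k$, and also the unit circle bundle of $\mathcal{O}(-k)\to\CP^{n-1}$. An \emph{exact filling} is a compact connected Liouville domain with this contact manifold as its boundary.

For $n\ge3$ and $k\ge 2$ the singularity is rigid by Schlessinger \cite{sch}, so there is no Milnor fiber. Stein fillings are excluded for topological reasons; see Eliashberg--Kim--Polterovich \cite{ekp} and Popescu-Pampu \cite{pp}. Those reasons do not apply to exact fillings, and Eliashberg conjectured that there are none when $k=2$. Zhou \cite{z1} proved this when $n$ is not a power of two, and Ghiggini--Niederkr\"uger \cite{gn} gave another proof for odd $n$. Zhou \cite{z2} then settled the conjecture and treated many other quotient singularities. These results concern terminal singularities, which for the scalar action means $k<n$. In that range every Reeb orbit has positive degree.

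The next case is $k=n$, the circle bundle of the canonical bundle of $\CP^{n-1}$. Here the shortest Reeb orbit has degree zero, and the Floer theory of a filling depends on an unknown count of holomorphic planes. To our knowledge this case has been open for every $n\ge3$. Our main result settles it.

\begin{theorem}\label{main}
For $n\ge3$ the standard contact lens space $S^{2n-1}/\Z_n$ has no exact filling.
\end{theorem}

The bound on $n$ is sharp, since $S^3/\Z_2$ is filled by the unit cotangent disk bundle of $S^2$. The complement of a neighborhood of a symplectic hyperplane section is an exact filling of the corresponding circle bundle (see for example \cite{dl}), so we obtain:

\begin{corollary}
For $n\ge 3$, no closed connected symplectic $2n$-manifold contains a standard symplectic $\CP^{n-1}$ that has normal bundle $\mathcal{O}(n)$ and is Poincar\'e dual to a multiple of the symplectic class.
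\end{corollary}

The method comes from Blakey--Chanda--Sun--Woodward \cite{bcsw}, who study Lagrangian fillings of Legendrian lifts in circle bundles. Two ideas from that paper are used. First, the disk potential of the Lagrangian in the base reappears in the lift, and a filling is constrained by a level set of that potential. Second, curves of least action in an exact filling cannot bubble, and their moduli spaces may impose more homological relations than the filling can satisfy. We apply both ideas to fillings of the contact manifold itself.

The basic object is the union $T$ of the Legendrian lifts of the Clifford torus in $\CP^{n-1}$. It is a Lagrangian torus in any completed filling $X$. Its disk potential, twisted by a class $\alpha\in H^2(X)$, has the form
\[ W=y\,\bigl(W_{\mathrm{Cliff}}+c_\alpha(t)\bigr). \]
Here $W_{\mathrm{Cliff}}$ is the potential of the Clifford torus, $y$ is the holonomy around the circle fiber, and the Laurent polynomial $c_\alpha$ counts disks that enter the filling. Exactness forces $-c_\alpha$ to be ramified at every point over each of the $n$ critical values of $W_{\mathrm{Cliff}}$. For example, for $T^*S^2$ one has $c_\alpha=t+t^{-1}$, which is ramified over $\pm2$. For $n\ge3$ only a constant can be ramified in this way.

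The rest of the argument takes place in a closed manifold $\ol X$ obtained by adding a copy of $\CP^{n-1}$ at infinity. The spheres of least area show that $\ol X$ is monotone (Theorem \ref{chern} below), which is what allows the use of the potential. The critical points of the potential then give at least $2n-2$ eigenvalues of quantum multiplication by the divisor at infinity. For $n\ge4$ this is more than the cohomology of $\ol X$ allows. For $n=3$ it forces a count of spheres to equal $-3$, while the same count is divisible by $9$.

\begin{remark}
Several other ideas are borrowed. Dominating a filling by a family of spheres goes back to the Eliashberg--Floer--McDuff theorem \cite{mcd}, and is the approach of \cite{gn}. Killing the unit of symplectic cohomology by an iterate of the shortest orbit is the approach of \cite{z1}; see \cite{z3} for recent developments. The appearance of plane counts in the Floer differential is due to Bourgeois--Oancea \cite{bo} and, for circle bundles with monotone compactification, to Diogo--Lisi \cite{dl}. Disks bounding a lifted Lagrangian were studied by Biran--Khanevsky \cite{bk} and in work of Diogo--Tonkonog--Vianna--Wu. The relation between critical values and eigenvalues is due to Auroux, Kontsevich and Seidel \cite{aur}. We make no claim about other non-terminal quotient singularities.
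\end{remark}

\section{Spheres of degree one}

In this section we compactify a filling and derive relations in its cohomology from the spheres of least area. From now on $n\ge3$, and we assume for contradiction that
\[ Z=S^{2n-1}/\Z_n \]
has an exact filling. Cohomology has rational coefficients unless stated otherwise.

Let $(X,\omega)$ be the completed filling. Write $z_0,\dots,z_{n-1}$ for the coordinates on $\C^n$, and normalize the standard form so that the unit disk in $\C$ has area one. After rescaling, there is a compact set $X_0\subset X$ and an identification
\[ X-X_0=\{|z|>1/4\}/\Z_n \]
preserving the Liouville forms. A compatible almost complex structure $J$ on $X$ is \emph{admissible} if it equals the standard structure $i$ on $\{|z|\ge1/2\}$.

\begin{definition} {\rm (Compactification)}
The complex manifold $(\C^n-\{0\})/\Z_n$ is the complement of the zero section in $\mathcal{O}(n)\to\CP^{n-1}$, with the zero section lying at $|z|=\infty$. Adding this section to $X$ gives a closed manifold
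\[ \ol X=X\cup D,\qquad D\cong\CP^{n-1}. \]
Every admissible $J$ extends over $D$. Let $\ell$ be the class of a line in $D$, let $\eta\in H^2(D)$ be the hyperplane class, and put
\[ h=\PD[D],\qquad \kappa=c_1(\ol X)-2h. \]
The \emph{degree} of a homology class $A$ is $h(A)$.
\end{definition}

We give $\ol X$ the symplectic form $\ol\omega$ of the symplectic cut at $|z|^2=2n$. Concretely, $\ol\omega$ equals $\omega$ on $X_0\cup\{|z|^2\le 3n/2\}$. On the end it is a $U(n)$-invariant K\"ahler form for $i$, giving $\ell$ area $2n$. It is compatible with every admissible $J$. Since $\ol\omega$ is exact on $X$ and $h(\ell)=n$, we have $[\ol\omega]=2h$. Thus every non-constant holomorphic sphere has positive degree.

For $0<j<2n$ let $I^j$ be the kernel of the restriction $H^j(\ol X)\to H^j(D)$, and let $I$ be the sum of these spaces.

\begin{lemma}\label{coh}
There is a splitting
\[ H^*(\ol X)=\operatorname{span}(1,h,\dots,h^n)\oplus I \]
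with $h\cup I=0$, and the Poincar\'e pairing is non-degenerate on $I$. The class $\kappa$ lies in $I^2$. Cycles in $X$ of positive dimension are dual to classes in $I$, and every class in $I^2$ has a non-zero multiple dual to a cycle in $X_0$.
\end{lemma}

\begin{proof}
Since $h|_D=n\eta$, the classes $1,h,\dots,h^{n-1}$ restrict to a basis of $H^*(D)$, and $\int h^n=n^{n-1}$. This gives the splitting. Multiplication by $h$ factors through restriction to $D$, so it kills $I$. The splitting is therefore orthogonal, and the pairing on $I$ is non-degenerate. Adjunction gives $c_1(\ol X)|_D=2n\eta$, so $\kappa\in I^2$. The last statements follow from $H^*(\ol X,D)\cong H_{2n-*}(X_0)$.
\end{proof}

For a class $A\in H_2(\ol X,\Z)$ of degree one, let $\M_A$ be the moduli space of unparametrized $J$-holomorphic spheres in class $A$. Such spheres have the least possible area, so they are simple and $\M_A$ is compact. None of them lies in $D\cup\{|z|\ge1/2\}$, where all degrees are multiples of $n$. Hence for generic admissible $J$ the spaces $\M_A$ are closed oriented manifolds \cite{ms}, finitely many of them non-empty, with
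\[ \dim\M_A=2(n-1+\kappa(A)). \]
Each sphere meets $D$ transversally in a single point, which defines a map
\[ e_A:\M_A\to D. \]
We also arrange that $p_0=[1:0:\dots:0]$ is a regular value of every $e_A$. When $\kappa(A)=0$ put
\[ d_A=\deg(e_A),\qquad\text{and let}\qquad N=\sum_{\kappa(A)=0}d_A. \]
Let $\pi:\U_A\to\M_A$ be the universal sphere and $\ev:\U_A\to\ol X$ the evaluation map. Write $\U_A(p_0)$ for the part of $\U_A$ over $e_A^{-1}(p_0)$. It has dimension $2\kappa(A)+2$, and is empty if $\kappa(A)<0$.

\begin{lemma}\label{relations}
Let $A$ be a class of degree one.
\begin{enumerate}
\item[(a)] If $\kappa(A)>0$, then $\int_{\U_A(p_0)}\ev^*a=0$ for all $a\in I$.
\item[(b)] If $\kappa(A)=0$, then $\int_{\U_A(p_0)}\ev^*\alpha=\alpha(A)d_A$ for all $\alpha\in I^2$. If moreover $d_A\ne0$, then $\kappa=0$ and
\[ \int_{\ol X}\alpha^n=(-n)^{n-1}\alpha(A)^n\qquad\text{for all }\alpha\in I^2. \]
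\item[(c)] If $n=3$ and $\kappa=0$, then the Gromov--Witten invariant $\langle\ell,\ell\rangle_A$ equals $d_A$. If in addition $\ell$ is divisible by $3$ in $H_2(\ol X,\Z)$ modulo torsion, then $9$ divides $d_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
We compute in the cohomology of the sphere bundle $\U_A$. The preimage $S=\ev^{-1}(D)$ is a section, dual to $\ev^*h$. Continue to write $\eta$ for the pull-back of $\eta$ to $\M_A$ or $\U_A$, and set
\[ U=\ev^*h-n\eta. \]
The class $U$ has degree one on the fibers and vanishes on $S$. Hence $U\cup\ev^*h=0$, and so
\[ U^2=-n\,\eta\, U. \]
For $a\in I$ the class $\ev^*a$ vanishes on $S$. By the Leray--Hirsch theorem $\ev^*a=U\,\pi^*a'$ for some $a'\in H^*(\M_A)$, and then
\begin{equation}\label{through}
\int_{\U_A(p_0)}\ev^*a=\int_{\M_A}\eta^{n-1}a'.
\end{equation}
In degree two this reads $\ev^*\alpha=\alpha(A)U$.

For (a) we may assume that $a$ has degree $2\kappa(A)+2$. Then $\kappa^{n-1}a$ has degree greater than $2n$, so it vanishes. Pulling back gives
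\[ 0=\int_{\U_A}\kappa(A)^{n-1}U^n\,\pi^*a'=(-n\kappa(A))^{n-1}\int_{\M_A}\eta^{n-1}a', \]
and (a) follows from \eqref{through}.

The first claim of (b) is also \eqref{through}. When $\kappa(A)=0$ the map $\ev$ has degree $d_A$, as one sees by counting the preimages of $p_0$. If $d_A\neq0$, then $\ev^*$ is injective. Since $\ev^*\kappa=\kappa(A)U=0$, we get $\kappa=0$. Also
\[ d_A\int_{\ol X}\alpha^n=\alpha(A)^n\int_{\U_A}U^n=\alpha(A)^n(-n)^{n-1}d_A. \]

For (c), we have $\PD(\ell)=h^2/3$, so $\ev^*\PD(\ell)=\eta\,\ev^*h$. The fiber integral of this class is $\eta$. Therefore
\[ \langle\ell,\ell\rangle_A=\int_{\M_A}\eta^2=d_A. \]
If $\ell=3B$ modulo torsion, then modulo torsion $\eta$ is three times the integral class $\pi_!\ev^*\PD(B)$. So $9$ divides $d_A$.
\end{proof}

\section{The Chern class of a filling}

In this section we show that the compactified filling is monotone.

\begin{theorem}\label{chern}
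There is a class $A$ of degree one with $\kappa(A)=0$ and $d_A\ne0$. Consequently $c_1(\ol X)=2h$.
\end{theorem}

The second statement follows from the first by Lemma \ref{relations}(b). The first is proved by a series of lemmas. If all the numbers $d_A$ vanish, we show that the symplectic cohomology of $X$ is zero. The planes bounding the shortest Reeb orbit must then carry a non-zero homology class, which Lemma \ref{relations} forbids.

We begin by choosing a non-degenerate contact form for which $J$ is still cylindrical. Fix rationally independent numbers $1<a_0<\dots<a_{n-1}$ very close to $1$, and define $\rho$ on $\C^n-\{0\}$ by
\[ \sum_j|z_j|^2\rho^{-1/a_j}=1. \]
This function is strictly plurisubharmonic, and $\rho/|z|^2\to\infty$ at infinity. In this section we replace the K\"ahler potential $|z|^2$ on the end of $X$ by a regularized maximum of $|z|^2$ and $\rho-C$, with $C$ large. The resulting exact form is still compatible with $J$.

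Near infinity, the new Liouville flow is the holomorphic flow $z_j\mapsto e^{s/2a_j}z_j$, so $i$ is cylindrical. The Reeb flow on a level set of $\rho$ rotates $z_j$ with speed proportional to $1/a_j$. Its closed orbits are the iterates $\gamma_j^k$ of the circles in the coordinate axes. The orbit $\gamma_j^k$ has period proportional to $ka_j$ and represents $k\in H_1(Z,\Z)=\Z_n$.

All orbits are elliptic, so their Conley--Zehnder indices have the same parity and all of them are good. We grade them by $|\gamma|=\mu_{CZ}(\gamma)+n-3$, using the invariant volume form $dz_0\wedge\dots\wedge dz_{n-1}$. In the frame that rotates with the scalar action, the linearized flow along $\gamma_j^k$ turns slightly positively in $j$ directions and slightly negatively in $n-1-j$ directions. That frame winds $k$ times against the volume form. Thus
\begin{equation}\label{degree}
|\gamma_j^k|=2(k+j-1),\qquad 1\le k\le n,\quad 0\le j\le n-1.
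\end{equation}
These degrees are non-negative. Only the shortest orbit $\gamma_0^1$ has degree zero.

\begin{lemma}\label{planes}
The holomorphic planes in $X$ asymptotic to $\gamma_0^1$ are the degree one spheres through $p_0$, with the point $p_0$ removed. They are regular, and their orientations agree with those of the spheres up to one overall sign.
\end{lemma}

\begin{proof}
Let $u=(u_0,\dots,u_{n-1})$ be such a plane near $w=\infty$. Then $u_0^n$ has a simple pole, and convergence to $\gamma_0^1$ means $|u_j|=o(|u_0|^{a_0/a_j})$ for $j>0$. So the single-valued functions $u_j/u_0$ tend to zero, and $u$ extends to a sphere meeting $D$ transversally at $p_0$ and nowhere else. Conversely, such a sphere has $u_j/u_0=O(1/w)$, which gives the required decay.

The same comparison of orders identifies the kernels and cokernels of the two linearized operators. These operators are complex linear outside a compact set. In both settings the orientation is obtained, up to a sign depending only on the orbit, by deforming to a complex linear operator on that compact set \cite{bm,ms}.
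\end{proof}

We recall the facts about symplectic cohomology that we need. We use rational coefficients, all homotopy classes of loops, and the $\Z_2$-grading. There is an exact triangle
\[ H^*(X)\to SH^*(X)\to SH^*_+(X)\xrightarrow{\ \delta\ }H^{*+1}(X), \]
whose first map is a unital ring homomorphism \cite{rit}.

Take $R$ large. Let $H$ be a Hamiltonian that vanishes on $\{\rho\le R\}$, is a convex function of $\rho$ on a thin collar, and is then linear with slope slightly above the period of $\gamma_0^n$. The Reeb orbits below this slope are $\gamma_0^n$ and the $\gamma_j^k$ with $k\le n-1$. After a small time-dependent perturbation \cite{cfhw}, each of them gives two Hamiltonian orbits $\check\gamma,\hat\gamma$, of degrees $|\gamma|$ and $|\gamma|+1$. These generate the positive Floer complex $(CF_+(H),d)$.

For a cycle $B$ in the region where $H$ vanishes, $\langle\delta x,B\rangle$ counts the Floer planes with input $x$ whose center lies on $B$. We call $\langle\delta x,\pt\rangle$ the \emph{unit coefficient} of $x$. The differential respects parity, but it need not respect the integer degrees, since $\kappa$ may be non-zero.

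We now stretch the neck along a level $\{\rho=R'\}$ just below $\{\rho=R\}$, as in \cite[Section 5]{bo} and \cite{z1}. The almost complex structure is $J$ on and below the neck, and is generic and time-dependent above it. The point used for unit coefficients is placed above the neck.

By the compactness theorem \cite{behwz,bo}, a limit of Floer curves has an \emph{upper level} in the symplectization of $Z$. This is a possibly broken Floer curve with negative punctures at Reeb orbits, and the punctures are capped by holomorphic buildings. The upper level has the following properties.

\begin{enumerate}
\item[(i)] Each of its components has a Hamiltonian input. The period of the input is at least the sum of the periods of the output and the punctures. This is Stokes' theorem, applied with a thin enough collar and with $R'$ close enough to $R$. In particular, the two ends of a Floer cylinder remain joined in the upper level.
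\item[(ii)] Its components are regular, because the almost complex structure there is time-dependent. With punctures at $\gamma_1,\dots,\gamma_m$, the cylinders from $x$ to $x'$ and the planes from $x$ through the point form moduli spaces of dimensions
\[ |x|-|x'|-1-\sum_i|\gamma_i|\qquad\text{and}\qquad |x|-(2n-2)-\sum_i|\gamma_i| \]
respectively. There are no Chern class terms, since the volume form is defined on the whole symplectization.
\end{enumerate}

\begin{lemma}\label{stretch}
Suppose the neck is sufficiently long. Consider the coefficient of $x'$ in $dx$ and put $r=|x|-|x'|-1$, or consider the unit coefficient of $x$ and put $r=|x|-(2n-2)$. If $r<0$, the coefficient vanishes. If $r=0$, it equals
\[ \sum_{m\ge0}\nu_mN^m, \]
where $\nu_m$ is a signed count of upper levels with $m$ punctures, all at $\gamma_0^1$.
\end{lemma}

\begin{proof}
All Reeb orbits that can occur have non-negative degree, and each breaking of the upper level costs one dimension. So by (ii) there are no limits when $r<0$. When $r=0$, the upper level of a limit is unbroken and rigid, and all of its punctures are at $\gamma_0^1$.

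This orbit has the least period, so each puncture is capped by a single plane in $X$. The planes are regular by Lemma \ref{planes}, so their indices are non-negative. The glued curve and the upper level are both rigid, so these indices sum to zero, and each plane is rigid.

All pieces are therefore regular and rigid, and they are joined along a simple non-degenerate orbit. By the gluing theorem \cite{bo,bm}, the Floer curves for a long neck correspond bijectively to the choices of an upper level together with a rigid plane at each puncture, and the signs multiply. The signed number of rigid planes is $\pm N$ by Lemma \ref{planes}.
\end{proof}

\begin{lemma}\label{differential}
Suppose that $N=0$ and that the neck is sufficiently long.
\begin{enumerate}
\item[(a)] The element $d\check\gamma_j^k$ is a combination of generators $\hat\gamma_{j'}^{k'}$ with $k'\le k$ and $k'+j'<k+j$.
\item[(b)] For $k\le n-1$ and $j\ge1$, the element $d\check\gamma_j^k$ is a non-zero multiple of $\hat\gamma_{j-1}^k$ plus terms with $k'<k$.
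\item[(c)] The element $d\check\gamma_0^n$ contains only terms with $k'+j'\le n-2$.
\item[(d)] The unit coefficient of $\check\gamma$ vanishes if $|\gamma|<2n-2$. The unit coefficient of $\check\gamma_0^n$ is non-zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from parity, property (i), Lemma \ref{stretch} and \eqref{degree}.

For (b), consider the subquotient complex spanned by the $2n$ generators with a given $k$. Their periods are so close together that (i) leaves no room for punctures. So the trajectories between them lie in the symplectization, and they lower the degree by exactly one. The coefficient of $\check\gamma_j^k$ in $d\hat\gamma_j^k$ vanishes because the orbit is good. The only possible arrows are then the $n-1$ arrows $\check\gamma_j^k\to\hat\gamma_{j-1}^k$.

The homology of this action window does not change when the $a_j$ are moved to a common value. At that point the orbits form a Morse--Bott family diffeomorphic to $Z$, and the homology is that of $Z$ with coefficients in an orientation local system \cite{kvk}. It has dimension at most two, since $Z$ is covered by a sphere. Hence all $n-1$ arrows are non-zero.

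For (c), a term with $k'+j'=n-1$ has $r=0$ and $1\le k'\le n-1$. An upper level with $m$ punctures gives the relation $k'+m=0$ in $H_1(Z,\Z)=\Z_n$. So $\nu_0=0$, and the coefficient vanishes because $N=0$.

The first part of (d) is the case $r<0$ of Lemma \ref{stretch}. For $\check\gamma_0^n$ we have $r=0$, so the unit coefficient is the number $\nu_0$ of unpunctured Floer planes in the symplectization. We compute this number by passing to the cover $\C^n-\{0\}$, as in \cite{z1}.

The orbit $\gamma_0^n$ lifts to the shortest Reeb orbit of the sphere. The positive complex of the lifted Hamiltonian on $\C^n$ is the Morse complex of a circle with $n$ minima and $n$ maxima. The minima are the lifts $y_1,\dots,y_n$ of $\check\gamma_0^n$. Because $\gamma_0^n$ is good, the deck group acts trivially on the homology of this complex, so the $y_i$ are homologous to one another.

The unit coefficient of $y_1$ is non-zero. Indeed $SH^*(\C^n)=0$, and all longer orbits of the sphere have higher degree. No punctures occur upstairs, since every Reeb orbit of the sphere has positive degree. Each plane counted by $\nu_0$ has a unique lift through a fixed lift of the point, and the input of that lift is one of the $y_i$. Therefore
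\[ \nu_0=\sum_i\langle\delta y_i,\pt\rangle=n\langle\delta y_1,\pt\rangle\ne0.\qedhere \]
\end{proof}

\begin{lemma}\label{vanishing}
If $N=0$, then $SH^*(X)=0$.
\end{lemma}

\begin{proof}
We correct $\check\gamma_0^n$ to a cycle without changing its unit coefficient. Put
\[ V=\operatorname{span}\{\hat\gamma_j^k\ |\ k+j\le n-2\},\qquad
V'=\operatorname{span}\{\check\gamma_{j+1}^k\ |\ k+j\le n-2\}. \]
By Lemma \ref{differential}(a) and (b), the differential maps $V'$ to $V$, and it is triangular with respect to $k$ with non-zero diagonal entries. So it is an isomorphism $V'\to V$. By (c) we have $d\check\gamma_0^n\in V$. Hence there is a cycle
\[ x=\check\gamma_0^n-x',\qquad x'\in V'. \]
The generators of $V'$ have degree at most $2n-4$, so $x$ has non-zero unit coefficient by (d). Thus $\delta[x]$ is a non-zero constant plus classes of positive degree. It is invertible in $H^*(X)$ and maps to zero in $SH^*(X)$. So the unit of $SH^*(X)$ vanishes.
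\end{proof}

\begin{proof}[Proof of Theorem \ref{chern}]
Suppose that $d_A=0$ for every degree one class with $\kappa(A)=0$. Then $N=0$, so $\delta$ is an isomorphism by Lemma \ref{vanishing}.

The generator $\check\gamma_0^1$ is a cycle, and its class in $SH^*_+(X)$ is non-zero. To see this, map it to the positive $S^1$-equivariant theory. The action spectral sequence of that theory has one generator $\check\gamma$ on its first page for each good Reeb orbit \cite{bo2,gutt}. These generators all have the same parity, so the spectral sequence degenerates and the image of $\check\gamma_0^1$ is non-zero. It follows that
\begin{equation}\label{nonzero}
\delta[\check\gamma_0^1]\ne0.
\end{equation}

We now compute this class directly. Its unit coefficient vanishes by Lemma \ref{differential}(d). Let $B$ be a generic cycle of positive dimension in $X_0$, and let $a\in I$ be its dual. Stretch the neck in the count $\langle\delta\check\gamma_0^1,B\rangle$.

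The center of the Floer plane lies below the neck. By (i), the upper level is a cylinder from $\check\gamma_0^1$ to the Reeb orbit $\gamma_0^1$, with no other punctures. Such cylinders are regular and rigid. Below the cylinder lies one holomorphic plane with a marked point on $B$. By gluing and Lemma \ref{planes},
\[ \langle\delta\check\gamma_0^1,B\rangle=\nu\sum_A\int_{\U_A(p_0)}\ev^*a, \]
where $\nu$ is a signed count of the upper levels. The terms with $\kappa(A)>0$ vanish by Lemma \ref{relations}(a). Those with $\kappa(A)=0$ vanish by Lemma \ref{relations}(b), since $d_A=0$. This contradicts \eqref{nonzero}.
\end{proof}

\section{The disk potential of the lifted torus}

In this section we compute the disk potential of the lifted Clifford torus, and show that it cannot depend on the second cohomology of the filling. We return to the forms $\omega$ and $\ol\omega$. Let
\[ T=\{|z_0|=\dots=|z_{n-1}|=1\}/\Z_n\subset X. \]
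Its first homology is the lattice
\[ H_1(T,\Z)=\Z^n+\Z v,\qquad v=(1/n,\dots,1/n). \]
Let $x_0,\dots,x_{n-1}$ and $y$ be the monomials corresponding to the standard basis vectors $e_0,\dots,e_{n-1}$ and to $v$, so that
\[ y^n=x_0\cdots x_{n-1}. \]

The torus bounds $n+1$ families of \emph{standard disks}. Those in class $A_j$ are the unit disks in the coordinate $z_j$, with the other coordinates constant. Those in class $A_\infty$ are the disks $w\mapsto w^{-1/n}z$ for $z\in T$, which meet $D$ once. All of them have area one and Maslov index two, and
\[ \partial A_j=e_j,\qquad \partial A_\infty=-v. \]

Together with $H_2(X)$, these classes span $H_2(\ol X,T)$ rationally. On $H_2(X)$ the area vanishes by exactness, and the Maslov index vanishes by Theorem \ref{chern}. So $T$ is monotone in both $X$ and $\ol X$. If $A\in H_2(\ol X,T)$ has boundary $(b_0,\dots,b_{n-1})$, then its Maslov index is
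\begin{equation}\label{maslov}
\mu(A)=2\Bigl(\sum_jb_j+2h(A)\Bigr).
\end{equation}

\begin{lemma}\label{disks}
Let $J$ be admissible. A $J$-holomorphic disk of Maslov index two in $\ol X$ bounding $T$ is either a standard disk, or is contained in $X$ and has boundary class $v$.
\end{lemma}

\begin{proof}
The proof is by the maximum principle. The functions
\[ \psi_j=\max\bigl(\log|z_j^n|,\ n\log(3/4)\bigr) \]
extend by a constant to plurisubharmonic functions on $X$, and they vanish on $T$. Let $u$ be a disk of Maslov index two with boundary class $(b_0,\dots,b_{n-1})$. Suppose it meets $D$ in $k\ge0$ points, counted with multiplicity. Let $G\ge0$ be the sum of the Green's functions of the unit disk with poles at these points.

The function $z_j^n$ has a simple pole along $D$. So $\psi_j\circ u-G$ is subharmonic on the disk, and it vanishes on the boundary. The integral of its outward normal derivative is $2\pi(nb_j+k)$. By the Hopf lemma,
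\[ nb_j+k\ge0,\qquad\text{with equality only if }\psi_j\circ u=G. \]
By \eqref{maslov} we have $\sum_j b_j=1-2k$. Summing the inequalities gives $k\le1$.

If $k=1$, then equality holds for every $j$. The disk stays in the end, and after reparametrization each $z_j^n\circ u$ is a unit multiple of $1/w$. So $u$ is a standard disk in class $A_\infty$.

If $k=0$, then the $b_j$ are non-negative with sum one, so the boundary class is $v$ or some $e_j$. In the latter case $|z_i\circ u|=1$ for all $i\ne j$, and $u$ is a standard disk in class $A_j$.
\end{proof}

The standard disks are regular. One disk of each family passes through each point of $T$, and it counts positively for the translation-invariant spin structure \cite{co}. By Gromov compactness, these counts and the list of boundary classes in Lemma \ref{disks} persist after a small generic perturbation of $J$. For a Maslov index two class $A$, let $m_A$ be the signed number of disks in class $A$ through a point of $T$.

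Let $\alpha\in I^2$ be dual to an integral cycle in $X_0$. It defines an integer $\alpha(A)$ for each relative class $A$, and this integer is zero on the standard classes. Put
\[ c_\alpha(t)=\sum_{\partial A=v}m_A\,t^{\alpha(A)}\in\Z[t,t^{-1}],\qquad c=c_\alpha(1)\in\Z. \]
The number $c$ does not depend on $\alpha$. By Lemma \ref{disks}, the twisted potential of $T$ in $X$ and the untwisted potential in $\ol X$ are
\begin{equation}\label{potentials}
W=\sum_jx_j+c_\alpha(t)\,y,\qquad \ol W=\sum_jx_j+c\,y+y^{-1}.
\end{equation}

We use the following standard facts about a monotone Lagrangian torus $T$ in a symplectic manifold $M$ that is closed or convex at infinity; see Biran--Cornea \cite{bc1,bc2}, Auroux \cite[Section 6]{aur} and Sheridan \cite[Section 2]{sh}. Let $\chi:H_2(M,T)\to\C^\times$ be a homomorphism, used to weight disks and spheres.

\begin{enumerate}
\item[(F1)] If $\sum_Am_A\,\chi(A)\,\partial A=0$ in $H_1(T,\C)$, then $HF(T,\chi)\ne0$.
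\item[(F2)] The group $HF(T,\chi)$ is a unital module over the quantum cohomology of $M$, twisted by $\chi$.
\item[(F3)] A class dual to a codimension two cycle $\Sigma$ disjoint from $T$ acts as the scalar $\sum_A(\Sigma\cdot A)\,m_A\,\chi(A)$.
\end{enumerate}

\begin{proposition}\label{constant}
The Laurent polynomial $c_\alpha$ is constant.
\end{proposition}

\begin{proof}
We first show that $c_\alpha$ is ramified wherever it takes one of $n$ given values. Let $\zeta^n=1$, and suppose that
\[ c_\alpha(t_0)=-n\zeta \]
for some $t_0\in\C^\times$. Weight the disks in $X$ by $t_0^{\alpha(A)}$ and by the local system $x_0=\dots=x_{n-1}=\zeta$, $y=1$. By \eqref{potentials}, the sum in (F1) is
\[ \zeta\sum_je_j+c_\alpha(t_0)\,v=\bigl(n\zeta+c_\alpha(t_0)\bigr)v=0. \]
So the Floer cohomology is non-zero. Since $X$ is exact, its quantum cohomology is the ordinary cohomology ring, in which $\alpha$ is nilpotent. By (F2) and (F3), the class $\alpha$ acts as the scalar $t_0c_\alpha'(t_0)$. Hence $c_\alpha'(t_0)=0$.

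Now suppose that $c_\alpha$ is non-constant, of degree $g$ as a self-map of $\CP^1$. If $-n\zeta$ is not its value at $0$ or $\infty$, then $c_\alpha+n\zeta$ has $g$ roots in $\C^\times$, counted with multiplicity. All of these roots are multiple, so they account for at least $g/2$ zeros of $c_\alpha'$.

If both $0$ and $\infty$ are poles, then $c_\alpha'$ has $g$ zeros in $\C^\times$. But the $n\ge3$ values $-n\zeta$ require at least $3g/2$ of them. If only one of $0$ and $\infty$ is a pole, then $c_\alpha'$ has at most $g-1$ zeros in $\C^\times$. But at least two of the values are of the above kind, and they require at least $g$ zeros. Both cases are impossible.
\end{proof}

Write $*$ for the product on the even quantum cohomology $QH(\ol X)$, with complex coefficients and with the Novikov variable set to one. Since $c_1(\ol X)=2h$, a sphere of degree $k$ lowers the cohomological degree of a product by $4k$.

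\begin{corollary}\label{modules}
Let $\mathcal{S}$ be the set of $s\in\C^\times$ such that $s^2=c+n\zeta$ for some $n$-th root of unity $\zeta$. For each $s\in\mathcal{S}$ there is a non-zero unital $QH(\ol X)$-module on which $h$ acts as $s$ and $I^2$ acts as zero. The set $\mathcal{S}$ has $2n$ elements if $c^n\ne(-n)^n$, and $2n-2$ elements otherwise.
\end{corollary}

\begin{proof}
Take the local system $y=1/s$, $x_j=\zeta/s$. For $\ol W$ the sum in (F1) is
\[ \bigl((n\zeta+c)/s-s\bigr)v=0, \]
so the Floer cohomology of $T$ in $\ol X$ is non-zero. Only the disks in class $A_\infty$ meet $D$, so $h$ acts as $y^{-1}=s$. A class $\alpha$ as above acts as $y\,c_\alpha'(1)$, which is zero by Proposition \ref{constant}. These classes span $I^2$ by Lemma \ref{coh}. Finally, the $n$ numbers $c+n\zeta$ are distinct, and one of them is zero exactly when $c^n=(-n)^n$.
\end{proof}

\section{Excluding exact fillings}

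In this section we prove Theorem \ref{main}. The idea is that the powers of $h$ in quantum cohomology become linearly dependent too soon for $h$ to have all the eigenvalues in Corollary \ref{modules}. Put
\[ K_m=\operatorname{span}(1,h,h^{*2},\dots,h^{*m}),\qquad
F_j=(I^2\oplus I^4\oplus\dots\oplus I^{2j})\otimes\C, \]
with $F_0=0$. The quantum power $h^{*m}$ differs from $h^m$ by classes of lower degree. So by Lemma \ref{coh}, for $0\le j\le n-1$ the even cohomology in degrees at most $2j$ is $K_j\oplus F_j$.

\begin{lemma}\label{powers}
The following hold in $QH(\ol X)$.
\begin{enumerate}
\item[(a)] For $1\le j\le n-1$ we have $h*F_j\subset K_{j-1}+F_{j-1}$.
\item[(b)] For $\alpha\in I^2$ we have $h*\alpha=0$ and $\sum_A\alpha(A)d_A=0$.
\item[(c)] We have $h^{*(n+1)}\in K_{n-1}+F_{n-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in I^{2j}$ the cup product $h\cup a$ vanishes. So $h*a$ has components only in degrees $2j-2,\,2j-6,\dots$, which gives (a).

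For $j=1$, the divisor axiom gives
\[ h*\alpha=\Bigl(\sum_A\alpha(A)d_A\Bigr)\cdot1. \]
The left side acts as zero on the non-zero modules of Corollary \ref{modules}. This gives (b).

The components of $h^{*(n+1)}$ lie in degrees $2n-2,\,2n-6,\dots$. By (b) and the Frobenius property,
\[ \int_{\ol X}h^{*(n+1)}\cup\alpha=\int_{\ol X}h^{*n}\cup(h*\alpha)=0\qquad\text{for all }\alpha\in I^2. \]
By Lemma \ref{coh}, the component of degree $2n-2$ is therefore a multiple of $h^{n-1}$. After subtracting the same multiple of $h^{*(n-1)}$, what remains has degree at most $2n-6$. This gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $n\ge4$]
Multiply the relation in Lemma \ref{powers}(c) repeatedly by $h$. By Lemma \ref{powers}(a),
\[ h^{*(n+1+j)}\in K_{n-1+j}+F_{n-3-j},\qquad 0\le j\le n-4. \]
The case $j=n-4$ gives a monic polynomial $P$ of degree $2n-3$ whose value at $h$ in $QH(\ol X)$ lies in $F_1=I^2\otimes\C$. By Corollary \ref{modules}, every element of $\mathcal{S}$ is a root of $P$. But $\mathcal{S}$ has at least $2n-2$ elements, which is a contradiction.
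\end{proof}

For $n=3$ the count of eigenvalues leaves one possible value of $c$. We exclude it by integrality.

\begin{proof}[Proof of Theorem \ref{main} for $n=3$]
By Lemma \ref{powers}(c) and the grading,
\begin{equation}\label{quartic}
h^{*4}=\beta\,h^{*2}+\beta'
\end{equation}
for some constants $\beta,\beta'$. So $\mathcal{S}$ has at most four elements. By Corollary \ref{modules} we have $c^3=-27$, and therefore $c=-3$. The squares of the elements of $\mathcal{S}$ are the two numbers $-3+3\zeta$ with $\zeta$ a primitive cube root of unity. They are the roots of $\lambda^2-\beta\lambda-\beta'$, so
\[ \beta=-9. \]

We determine $N$ by computing $\int h^{*5}$ in two ways. We have $\int h^{*3}=\int h^3=9$ and $\int h=0$, so \eqref{quartic} gives
\[ \int_{\ol X}h^{*5}=9\beta=-81. \]
On the other hand, $h*h=h^2+N$ and $h^2=3\,\PD(\ell)$. By Lemma \ref{relations}(c) and the divisor axiom,
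\[ \int_{\ol X}h^{*5}=\sum_A\langle h^2,h^2,h\rangle_A+2N\int_{\ol X}h^3=9N+18N. \]
Hence
\begin{equation}\label{minusthree}
N=-3.
\end{equation}

Next we show that $\ell$ is divisible by $3$. Let $\alpha\in I^2$. By Lemma \ref{relations}(b), every class $A$ with $d_A\ne0$ satisfies
\[ 9\,\alpha(A)^3=\int_{\ol X}\alpha^3. \]
So the rational number $\alpha(A)$ is the same for all such classes. By Lemma \ref{powers}(b) and \eqref{minusthree}, this common value is zero.

Choose $A$ with $d_A\ne0$. The class $3A-\ell$ pairs to zero with $h$ and with $I^2$, so it is torsion. By Lemma \ref{relations}(c), every one of the numbers $d_{A'}$ is then divisible by $9$, and so is their sum $N$. This contradicts \eqref{minusthree}.
\end{proof}

\end{document}
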